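# The Tate conjecture in the supercuspidal cohomology of the Picard and Siegel Rapoport–Zink towers

Claude

*Autonomous unpublished manuscript*

## Introduction

### General motivation

Langlands's conjecture on Shimura varieties describes the *motive* cut out by an automorphic representation. Its local counterpart is Kottwitz's conjecture. Fargues [F] proved it for linear groups and for stable packets of the unitary group in three variables, but only in ℓ-adic cohomology.

Rigid spaces now have motives, so the local question can be asked in its original form. A supercuspidal parameter has finite image. The Tate conjecture therefore suggests that the corresponding part of the motive is an Artin motive up to a half-integral twist, so that this part of the cohomology consists of algebraic classes. The ℓ-adic results do not imply this, because the ℓ-adic realization is not known to be full or conservative.

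We prove this prediction for U(3) and, with one exception, for SO(5) = PGSp(4). There is no restriction on p, on the base field, or on the level.

### Local Shimura varieties and their motives

Let F be a finite extension of **Q**_p, C the completion of an algebraic closure of F, and k the residue field of C. Motives have coefficients in Λ = Q̄. The group G is one of the following:

- the split group SO(2m+1), in which case we put F′ = F;
- the quasi-split group U(2m+1) of an arbitrary quadratic extension F′/F.

In both cases B(G) has two basic classes b.

Let φ be a supercuspidal parameter of G. In the standard representation it is a sum φ₁ ⊕ … ⊕ φ_r of distinct irreducible representations of W_{F′}, and its centralizer is S_φ = {±1}^r. Let Π_φ be the union of the packets of φ on the two groups G_b(F). It consists of 2^r supercuspidal representations.

Let V be a representation of Ĝ and T_V the motivic Hecke operator of [S2]. For members π of G_b(F) and π′ of G_{b′}(F), put

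$$M_V(\pi,\pi')=\big(i_{b'}^*T_V\,i_{b!}\pi\otimes\pi'^\vee\big)_{G_{b'}(F)}.$$

This is a motive on Div¹_{F′}, that is, a motive over C with a Weil descent datum.

Suppose V has minuscule highest weight μ. Let 𝓜 be the local Shimura variety at infinite level over C, which classifies modifications of type μ between 𝓔_b and 𝓔_{b′}. Let d be its dimension. Then

$$M_V(\pi,\pi')_C=\big(R\Gamma_c(\mathcal M)\otimes\pi\otimes\pi'^\vee\big)_{G_b(F)\times G_{b'}(F)}(d/2)[d].\tag{1}$$

The half twist is defined by a supersingular elliptic curve 𝔼 (§1.1).

### Precise statements

The character group of S_φ acts simply transitively on Π_φ (§5). Write δ_{π,π′} for the character carrying π to π′.

**Theorem 1.** *There is an isomorphism of motives on* Div¹_{F′}

$$M_V(\pi,\pi')\simeq \mathrm{Hom}_{S_\varphi}(\delta_{\pi,\pi'},\,V\circ\varphi),$$

*the right side being an Artin motive, for every V in each of the following cases.*

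1. *G = U(3), and φ, π, π′ are arbitrary.*
2. *G = SO(5), and either φ is irreducible, or neither π nor π′ is the non-generic member of the packet of the split group.*
3. *G = U(2m+1), and φ restricted to W_{F′} is irreducible.*

**Corollary.** *In these cases, let μ be minuscule. If d is even, the cycle class map*

$$\mathrm{Hom}\big(\Lambda,M_V(\pi,\pi')_C\big)\otimes\overline{\mathbf Q}_\ell\longrightarrow \big(H^d_c(\mathcal M,\overline{\mathbf Q}_\ell(d/2))\otimes\pi\otimes\pi'^\vee\big)_{G_b(F)\times G_{b'}(F)}$$

*is bijective. If d is odd, this part of H^d_c is spanned by images of H¹(𝔼) under motivic correspondences.*

A Hecke operator for Res_{F/Q_p} G is a composite of operators T_V. Case 1 therefore covers all signatures, as does the U(3) theorem of [F].

In arbitrary rank we prove a weaker statement.

**Theorem 2.** *For all G, φ, π, π′ as above, there is a motive L(π,π′) over k with L(π,π′)^{⊗2} ≃ Λ such that, for every V,*

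$$M_V(\pi,\pi')\simeq \mathrm{Hom}_{S_\varphi}(\delta_{\pi,\pi'},V\circ\varphi)\otimes L(\pi,\pi').$$

The geometric heart of the paper is the following result, which needs no hypothesis on parameters.

**Theorem 3.** *Let G be U(3) or SO(5), V the standard representation, and ψ a generic character of the maximal unipotent subgroup N(F). For every basic b and every smooth representation σ of G_b(F), the Whittaker coefficient*

$$\big(i_1^*T_V\,i_{b!}\sigma\otimes\psi\big)_{N(F)}$$

*is, over C, a motive of abelian type.*

These results fall short of the general conjecture. We do not show that L(π,π′) is trivial outside the cases of Theorem 1, and we do not treat parameters with monodromy.

### A brief history

The ℓ-adic theory for these groups was developed after [F] in [FS], [HKW], [Ha], [BHN] and [DHKZ], among others. Scholze [S1], [S2] made the Hecke operators motivic and deduced that L-parameters are independent of ℓ. His argument does not determine the motives of the towers.

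Algebraic cycles have been obtained from explicit geometry. Examples are the affinoids of the Lubin–Tate tower found by Yoshida, Boyarchenko–Weinstein and Imai–Tsushima, and the supersingular loci studied by Vollaard, Helm–Tian–Xiao and Xiao–Zhu. I know of no such description for the Picard or Siegel tower at arbitrary level.

The last step of our proof uses the Tate conjecture for abelian varieties over finite fields. This follows from the recent proof of the Hodge conjecture for CM abelian varieties [O], by a theorem of Milne [Mi]. Theorems 2 and 3 do not depend on it.

### The approach used

We use no integral model. A Whittaker coefficient is an iterated integral over one-dimensional Banach–Colmez spaces. Iterated fibrations in curves usually produce motives that are not of abelian type, because the Jacobians of the fibres vary.

Here, however, each Banach–Colmez space and the sheaf to be integrated on it are defined over k. Only the additive character is not. Over k, such a space minus its origin is, up to pro-étale torsors, the spectrum of the field k((t^{1/p^∞})). A motive over this field is potentially an extension of constant motives. So the fibres do not vary, and each integration contributes only the motive of a curve.

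Several ingredients come from elsewhere. Integrating one root subgroup at a time goes back to Drinfeld and Laumon, and its transposition to the Fargues–Fontaine curve is due to Fargues and to Anschütz–Le Bras [AL]. Lemma 4.1 is the minuscule case of the geometry behind the Casselman–Shalika formula. The ℓ-adic version of the permutation argument in §5 appears in [Ha] and [BHN].

### Description of the different parts

Part I proves that abelian type is preserved by the integrations just described. Part II deduces Theorem 3. Part III proves Theorems 2 and 1.

---

# Part I. Motives of abelian type

## 1. Preliminaries

### 1.1. Berkovich motives

For a small v-stack Y over k, let 𝒟(Y) be the category of overconvergent motivic sheaves of [S1], [S2], with coefficients in Λ. Open substacks are always partially proper, so they correspond to open subsets of Berkovich spaces.

The letters K and K′ denote valued extensions of k isomorphic to the completed algebraic closure of k((t)). The tilt of C is such a field, and we identify 𝒟(C) with 𝒟(C^♭). For Y over K, we write RΓ_c(Y,−) for the direct image with compact support in 𝒟(K).

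We use the following results of [S1] and [S2].

- The categories 𝒟 have six functors, satisfying base change, the projection formula and excision. The functor f_! is defined for analytic varieties, for positive and negative Banach–Colmez spaces, and for classifying stacks of p-adic Lie groups.
- 𝒟(k) is Voevodsky's category of motives over k. For a p-adic Lie group H, the category 𝒟(∗/H) consists of the smooth representations of H with coefficients in 𝒟(k). The direct image with compact support is the functor of coinvariants.
- There is a nearby cycles functor Ψ: 𝒟(C) → 𝒟(k). It preserves colimits and tensor products, and it is left inverse to pullback.

Let 𝔼 be a supersingular elliptic curve over k. Since End(𝔼) ⊗ Λ = M₂(Λ), the summand h¹(𝔼) of RΓ(𝔼) is the sum of two copies of a motive ℍ with ℍ^{⊗2} ≃ Λ(−1)[−2]. Put Λ(−1/2) = ℍ[1]. Together with a choice of √p in Λ, this provides the half twists in the Satake normalization.

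For a class of objects 𝒮, let ⟨𝒮⟩ be the smallest full stable subcategory containing 𝒮 and closed under direct sums. It is closed under colimits and direct summands.

**Definition 1.1.** Let 𝒜(k) be the subcategory of 𝒟(k) generated in this sense by the Tate twists of motives of abelian varieties. Let 𝒜(K) be the subcategory of 𝒟(K) generated by the pullbacks of objects of 𝒜(k). Objects of either category are said to be *of abelian type*.

A sheaf A ∈ 𝒟(Y) is *abelian* if its pullback along every map Spd K → Y lies in 𝒜(K).

These categories are closed under tensor products, and 𝒜(k) contains the motives of curves. We have Ψ(𝒜(C)) ⊂ 𝒜(k). A pullback of an abelian sheaf is abelian.

### 1.2. Torsors

Torsors are always taken under locally profinite groups, except for algebraic torsors on the Fargues–Fontaine curve. An H-torsor q: Ỹ → Y and a smooth representation σ of H define a sheaf 𝓛_σ on Y.

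An *Artin sheaf* is a sheaf of the form j_!𝓛_σ, where j is an open immersion and the torsor is given over its source.

**Lemma 1.2.** *For every A ∈ 𝒟(Y), we have A ⊗ 𝓛_σ ∈ ⟨q_!q^\*A⟩. In particular A ∈ ⟨q_!q^\*A⟩.*

*Proof.* For H′ compact open, the representation c-Ind_{H′}^H Λ is a direct summand of C_c^∞(H). The representation σ has a resolution by direct sums of such representations. The sheaf attached to C_c^∞(H) is q_!Λ, so 𝓛_σ ∈ ⟨q_!Λ⟩. Now tensor with A and apply the projection formula. ∎

## 2. Curves

**Lemma 2.1.** *If U is a smooth K-analytic curve without boundary, then RΓ_c(U) ∈ 𝒜(K).*

*Proof.* By semistable reduction, in the form of the existence of triangulations [D], there is a closed discrete set of type 2 points whose complement is a disjoint union of open discs and open annuli. Discs and annuli have Tate motives. By excision it remains to treat the motive of a single type 2 point y. This motive depends only on the valued extension 𝓗(y) of K.

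The residue field of 𝓗(y) is the function field of a smooth projective curve Y₀ over k. Lift a separating transcendence basis to a function τ near y. By the Grauert–Remmert stability theorem, 𝓗(y) is a finite unramified extension of the completion of K(τ). It is therefore determined by its residue field.

Since k ⊂ K, it follows that 𝓗(y) is isomorphic to the field of the Gauss point of (Y₀ ⊗_k K)^an. The complement of that point is a disjoint union of open discs. The motive of the whole curve is the pullback of the motive of Y₀. A second excision finishes the proof. ∎

**Lemma 2.2.** *Let P be obtained from the punctured open unit disc over K by finitely many operations, each of which is passage to an open subset or to a torsor. Then RΓ_c(P) ∈ 𝒜(K).*

*Proof.* Call a *pro-curve* a cofiltered limit of curves U_i as in Lemma 2.1, with finite étale transition maps. Its compactly supported motive is the colimit of the RΓ_c(U_i), so it lies in 𝒜(K). An open subset of a pro-curve is a filtered union of pro-curves, so its motive also lies in 𝒜(K). By the Čech resolution, the same holds for any space that is locally a pro-curve.

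It remains to check that being locally a pro-curve passes to a torsor P′ → P. The Galois group of a point of P is compact. So the structure group reduces to a compact open subgroup at that point, and hence on a neighbourhood of it.

We may thus assume that P = lim U_i and that P′ is a limit of finite étale covers of P. Over the inverse image of a relatively compact open subset of some U_i, each of these covers descends to a finite level. There P′ is a pro-curve. ∎

## 3. Integration along a Banach–Colmez line

In this section the Fargues–Fontaine curve may be formed over F or over F′. For r ≥ 1, let

$$\mathbb L_r=\mathcal{BC}(\mathcal O(-1/r)[1]),\qquad \Gamma_r=\mathrm{Aut}(\mathcal O(-1/r)).$$

Thus 𝕃_r is the v-sheaf *over k* of extensions of 𝒪 by 𝒪(−1/r).

Let Y be the sheaf of fibrewise nonzero maps 𝒪(−1/(r+1)) → 𝒪. By [FS, II.2.5],

$$Y\simeq \mathrm{Spd}\,k((t^{1/p^\infty})).$$

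Let Ỹ be the sheaf of exact sequences

$$0\to\mathcal O(-1/r)\to\mathcal O(-1/(r+1))\to\mathcal O\to0.$$

**Lemma 3.1.** *The sheaf Ỹ is a Γ_{r+1}-torsor over 𝕃_r ∖ {0} and a Γ_r-torsor over Y.*

*Proof.* Fibrewise semistable bundles are pro-étale locally constant, so it is enough to argue at geometric points. There, a bundle of degree −1 whose slopes are all negative is stable.

An extension of 𝒪 by 𝒪(−1/r) has slopes at most 0, and a nonzero section would split it. So a nonsplit extension is isomorphic to 𝒪(−1/(r+1)).

Conversely, the image of a nonzero map 𝒪(−1/(r+1)) → 𝒪 is a line bundle of degree greater than −1. The map is therefore surjective. Its kernel has degree −1 and negative slopes, so it is isomorphic to 𝒪(−1/r). ∎

**Proposition 3.2.** *Let A be an abelian sheaf on [𝕃_r/Γ_r], and let 𝓛 be an Artin sheaf on 𝕃_{r,K}. Then*

$$R\Gamma_c(\mathbb L_{r,K},\,A\otimes\mathcal L)\in\mathcal A(K).$$

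Note that A is defined over k, whereas 𝓛 need not be.

*Proof.* The origin contributes a direct sum of copies of a stalk of A, which lies in 𝒜(K). By excision we may assume that 𝓛 is extended by zero from an open subset U of (𝕃_r ∖ {0})_K, where it is attached to a torsor Ũ → U.

Let K′ be the completed algebraic closure of k((t)), so that Spd K′ → Y is a torsor under a profinite group. Put

$$P=\widetilde U\times_{\mathbb L_r}\widetilde Y\times_Y\mathrm{Spd}\,K'.$$

The map P → U is a composite of three torsors. By Lemma 1.2 it is enough to show that RΓ_c(P,A) ∈ 𝒜(K).

Since Y = Ỹ/Γ_r, the map P → [𝕃_r/Γ_r] factors through Spd K′. The pullback of A to K′ lies in 𝒜(K′), which is generated by motives M pulled back from 𝒜(k). For such an M, the projection formula gives

$$R\Gamma_c(P,M)=M_K\otimes R\Gamma_c(P).$$

Finally, Y × Spd K is the punctured open unit disc over K, up to perfection. We obtain P from it by passing to the torsor Ỹ_K, then to an open subset, and then to two further torsors. So RΓ_c(P) ∈ 𝒜(K) by Lemma 2.2. ∎

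---

# Part II. Whittaker coefficients

## 4. Proof of Theorem 3

Let G be U(3) or SO(5), with Borel subgroup B = TN. Let Z ≃ **G**_a be the centre of N. The character ψ is trivial on Z(F). Put A = i_{b!}σ.

The pullback of A along any map to Bun_G is an Artin sheaf, because the basic stratum is an open substack ∗/G_b(F).

### 4.1. Bruhat cells

Let x be the point of the Fargues–Fontaine curve defined by C. Let Fl be the flag variety over C of the modifications of the trivial bundle at x that enter into T_V. It is a projective plane for U(3) and a quadric threefold for SO(5). By base change, the Whittaker coefficient is, up to twist and shift,

$$R\Gamma_c([\mathrm{Fl}/N(F)],\,A\otimes\psi).$$

Each T_C-fixed point λ of Fl gives a T-bundle 𝓔_λ, in which every absolute root has degree −1, 0 or 1. The Bruhat cell S_λ through λ is the product of the positive root groups of degree −1. By excision it is enough to show that each

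$$W_\lambda=R\Gamma_c([S_\lambda/N(F)],\,A\otimes\psi)$$

lies in 𝒜(C).

If S_λ is a point, this follows from Lemma 1.2. If S_λ is an affine line, it is the quotient of the perfectoid open disc 𝓑𝓒(𝒪(1))_C by F. Lemmas 1.2 and 2.2 then apply, after excising the origin of the disc.

For the remaining cells we use the following description. For a T-stable subgroup or subquotient N′ of N, write N′_λ for its twist by 𝓔_λ.

**Lemma 4.1.** *Let N′ ⊂ N be a T-stable F-subgroup. Assume that all its roots have degree 0 or −1, and that it contains every positive root group of degree −1. Then [S_λ/N′(F)] is the stack of N′_λ-torsors, compatibly with the maps to* Bun_G.

*Proof.* Let N⁰ ⊂ N′_C be generated by the root groups of degree 0. Then S_λ = N′_C/N⁰.

The sections of N′_λ are the sections of N′ whose value at x lies in N⁰. So an N′_λ-torsor is an N′-torsor together with a reduction to N⁰ at x.

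By dévissage to 𝒪, the stack of N′-torsors is ∗/N′(F). This gives the isomorphism. The associated G-bundle is the corresponding modification by construction. ∎

### 4.2. Integration along the centre

Let H be a subgroup of G containing Z as a normal subgroup, and assume that H/Z acts on Z through a character. An H/Z-bundle then determines a line bundle, the twist of Z. Over the locus where this line bundle has degree −1, let

$$A_H\in\mathcal D(\mathrm{Bun}_{H/Z})$$

be the direct image with compact support of the pullback of A to Bun_H.

**Lemma 4.2.** *The sheaf A_H is abelian.*

*Proof.* A line bundle on the Fargues–Fontaine curve has no H². So a K-point of Bun_{H/Z} lifts to Bun_H, and the fibre over it is 𝕃_{1,K}. The restriction of A to this fibre is an Artin sheaf. Apply Proposition 3.2 with the constant abelian sheaf Λ. ∎

### 4.3. The cells of dimension two

For U(3), the cell of dimension two is the open one. Take N′ = N. The highest root and one of the two simple absolute roots have degree −1, and the other simple root has degree 0. Hence Z_λ has degree −1. The quotient N′/Z is Res_{F′/F}**G**_a, and (N′/Z)_λ is a line bundle of degree −1 on the curve for F′.

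For SO(5), write the positive roots as e₁−e₂, e₂, e₁ and e₁+e₂. A T-bundle is a pair of line bundles (𝓙₁,𝓙₂). The cells are as follows.

| (𝓙₁, 𝓙₂) | positive roots of degree −1 |
|---|---|
| (𝒪(x), 𝒪) | none |
| (𝒪, 𝒪(x)) | e₁−e₂ |
| (𝒪, 𝒪(−x)) | e₂, e₁+e₂ |
| (𝒪(−x), 𝒪) | e₁−e₂, e₁, e₁+e₂ |

For the third cell, let N′ be generated by the root groups of e₂ and e₁+e₂. It is normal in the subgroup generated by the root groups of e₁, e₂ and e₁+e₂, which is in turn normal in N. By Lemma 1.2, applied twice, we may replace N(F) by N′(F) in the definition of W_λ. Again Z_λ and (N′/Z)_λ are line bundles of degree −1.

In both cases put H = TN′. Lemma 4.1 and the projection formula reduce us to

$$R\Gamma_c(\mathbb L_{1,C},\,A_H\otimes\psi),$$

where 𝕃_{1,C} is the stack of (N′/Z)_λ-torsors.

Every T-bundle over C^♭ is isomorphic to the bundle of an isocrystal. After choosing such an isomorphism for 𝓔_λ, the map 𝕃_{1,C} → Bun_{H/Z} factors through 𝕃₁. It even factors through [𝕃₁/Γ₁], because T(F) contains a copy of Γ₁ acting on N′/Z by scalars. Lemma 4.2 and Proposition 3.2 now give W_λ ∈ 𝒜(C).

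This proves Theorem 3 for U(3).

### 4.4. The open cell for SO(5)

Let H be the stabilizer of the isotropic plane. An H/Z-bundle is an exact sequence

$$0\to\mathcal F\to\mathcal G\to\mathcal O\to0\tag{2}$$

with 𝓕 of rank two. The twist of Z is det 𝓕.

Let 𝒬 = [𝕃₁/Γ₁] be the stack over k of exact sequences

$$0\to\mathcal J\to\mathcal F\to\mathcal O\to0\tag{3}$$

with 𝓙 a line bundle of degree −1. Let f: 𝒬′ → 𝒬 classify in addition a sequence (2).

Pushing (2) out along 𝓕 → 𝒪 gives an extension of 𝒪 by 𝒪. This defines a map 𝒬′ → ∗/F. The resulting map 𝒬′ → 𝒬 × ∗/F has fibres 𝕃₁, so f_! is defined.

Write ψ = ψ₁ψ₂ according to the simple roots e₁−e₂ and e₂. Regard ψ₂ as a sheaf on 𝒬′ through the map to ∗/F, and put

$$A'=f_!(A_H\otimes\psi_2)\in\mathcal D(\mathcal Q).$$

**Lemma 4.3.** *The sheaf A′ is abelian.*

*Proof.* Consider a K-point of 𝒬.

Suppose that (3) is nonsplit there. Then 𝓕 ≃ 𝒪(−1/2), and the fibre of f is 𝕃_{2,K}. Its map to Bun_{H/Z} factors through [𝕃₂/Γ₂]. The sheaf A_H is abelian and ψ₂ is an Artin sheaf, so Proposition 3.2 applies.

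Suppose that (3) is split. Then the fibre is 𝕃_{1,K} × ∗/F, and by Lemma 1.2 we may replace it by 𝕃_{1,K}. The map from this space to Bun_{H/Z} adds a trivial summand to an extension of 𝒪 by 𝓙. It therefore factors through [𝕃₁/Γ₁], and Proposition 3.2 applies again. ∎

For the open cell, apply Lemma 4.1 with N′ = N. It identifies [S_λ/N(F)] with

$$\mathbb L_{1,C}\times_{\mathcal Q}\mathcal Q'\times_{\mathrm{Bun}_{H/Z}}\mathrm{Bun}_H,$$

where 𝕃_{1,C} classifies the sequences (3) with 𝓙 = 𝒪(−x). Base change and the projection formula give

$$W_\lambda=R\Gamma_c(\mathbb L_{1,C},\,A'\otimes\psi_1).$$

By Lemma 4.3 and Proposition 3.2, this lies in 𝒜(C). Theorem 3 is proved. ∎

---

# Part III. Application to the motives of local Shimura varieties

## 5. The invertible motives of a packet

Let G again have arbitrary rank. We use three known results.

**(i) The spectral action** ([FS, X.1–X.2], made motivic in [S2]). The parameter φ defines a connected component BS_φ of the stack of parameters, and hence a direct factor 𝒟_φ of 𝒟(Bun_G). The category Rep(S_φ) acts on 𝒟_φ by 𝒟(k)-linear functors Act_χ, and

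$$T_V\simeq\bigoplus_\chi \mathrm{Act}_\chi\boxtimes\mathrm{Hom}_{S_\varphi}(\chi,V\circ\varphi).\tag{4}$$

This structure is compatible with ℓ-adic realization.

**(ii) Compatibility of correspondences** ([DHKZ, §1.3]). For these groups and their inner forms, the Fargues–Scholze parameter of a representation is the semisimplification of its classical parameter.

**(iii) The Kottwitz conjecture without the Weil action** ([HKW, Theorem 1.0.2]). Let π and π′ be members of Π_φ, with π on the quasi-split form b = 1. The ℓ-adic realization of M_V(π,π′) has Euler characteristic dim Hom_{S_φ}(δ,V), where δ is the character of S_φ attached to the pair by endoscopy. The error term of [HKW] vanishes because of (ii).

In arbitrary rank, (ii) and (iii) rest on the endoscopic classification of Arthur and Mok, and share its hypotheses.

The idempotent cutting out 𝒟_φ acts on each stratum through the Bernstein centre, where it is the idempotent of [FS]. On a non-basic stratum it vanishes, since the parameters occurring there factor through proper Levi subgroups. On the basic strata it cuts out Π_φ, by (ii). The members of Π_φ are supercuspidal and the centres of the groups are compact. Therefore

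$$\mathcal D_\varphi=\bigoplus_{\pi\in\Pi_\varphi}\mathcal D(k)\cdot\pi .$$

For a character χ of S_φ, the functor Act_χ is a 𝒟(k)-linear autoequivalence of this category. Since End(Λ) = Λ in 𝒟(k), it permutes the factors. Hence

$$\mathrm{Act}_\chi(\pi)=(\chi\pi)\otimes L(\chi,\pi)$$

for some member χπ of Π_φ and some invertible motive L(χ,π).

Every character of S_φ occurs in some V. So (iii) and (4) show that the action (χ,π) ↦ χπ is transitive. Both sets have 2^r elements, so it is simply transitive.

We may therefore write L(π,π′) for L(δ_{π,π′},π). Then

$$L(\pi,\pi)\simeq\Lambda,\qquad L(\pi,\pi'')\simeq L(\pi,\pi')\otimes L(\pi',\pi''),\tag{5}$$

and (4) becomes

$$M_V(\pi,\pi')\simeq\mathrm{Hom}_{S_\varphi}(\delta_{\pi,\pi'},V\circ\varphi)\otimes L(\pi,\pi').\tag{6}$$

## 6. Proof of Theorem 2

It remains to show that L(π,π′)^{⊗2} ≃ Λ.

Let V be the standard representation. It decomposes as ⊕ ε_i ⊠ φ_i, where the characters ε_i generate the character group of S_φ. Put n_i = dim φ_i. By (5) we may assume that π′ = ε_iπ.

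Inverting a modification exchanges b with b′ and V with V^∨. By (1), over C,

$$M_{V^\vee}(\pi',\pi)\simeq M_V(\pi^\vee,\pi'^\vee).$$

We claim that the right side is isomorphic to M_{V^∨}(π,π′).

For odd orthogonal groups this is immediate, since V is self-dual and so is every irreducible representation of G_b(F) [MVW, Chapter 4].

For odd unitary groups, use the automorphism g ↦ ḡ of G. It acts on Bun_G, preserves each basic stratum, and exchanges T_V with T_{V^∨}. On each G_b it induces an outer automorphism. Since the number of variables is odd, G_b(F) surjects onto G_{b,ad}(F). Any two outer automorphisms therefore differ by conjugation by an element of G_b(F). By [MVW, Chapter 4], they carry each irreducible representation to its contragredient. This proves the claim.

Now apply (6) and the functor Ψ. We obtain

$$L(\pi',\pi)^{\oplus n_i}\simeq L(\pi,\pi')^{\oplus n_i}.$$

Both motives have endomorphism ring Λ, so L(π′,π) ≃ L(π,π′). By (5), their tensor product is Λ. ∎

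## 7. Proof of Theorem 1

**Lemma 7.1.** *If L ∈ 𝒜(k) and L^{⊗2} ≃ Λ, then L ≃ Λ.*

*Proof.* The Tate conjecture holds for abelian varieties over finite fields ([O], [Mi]). By Kahn [K], it follows that for these varieties rational and numerical equivalence agree, and the higher K-groups are torsion.

Consequently, Chow motives of abelian type over k form a semisimple category, and Hom(M,M′[j]) = 0 for any two of them when j ≠ 0. Every compact object of 𝒜(k) is thus a finite direct sum of shifts of such Chow motives.

The motive L is invertible, hence compact and indecomposable. So L = M[j] for a Chow motive M of abelian type. The isomorphism L^{⊗2} ≃ Λ forces j = 0.

Both M and this isomorphism are defined over a finite field. The ℓ-adic realization of M is therefore a line in degree 0 on which a power of Frobenius acts trivially. The Tate conjecture provides morphisms Λ → M and M → Λ with nonzero realizations. Their composite is a nonzero scalar, and M is indecomposable, so M ≃ Λ. ∎

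Write π ∼ π′ if L(π,π′) ≃ Λ. By (5) this is an equivalence relation. By (6), Theorem 1 asserts that π ∼ π′ in the three cases listed.

**Lemma 7.2.** *Let G be U(3) or SO(5), and let π₀ be the generic member of Π_φ. Then π₀ ∼ ε_iπ₀ for every i.*

*Proof.* The generic member exists by [GRS] and [GT]. Choose ψ so that (π₀ ⊗ ψ)_{N(F)} ≠ 0, and apply Theorem 3 to σ = ε_iπ₀.

By (4), the motive L(ε_iπ₀,π₀)_C is a direct summand of the Whittaker coefficient. It therefore lies in 𝒜(C). Applying Ψ gives L(ε_iπ₀,π₀) ∈ 𝒜(k). Theorem 2 and Lemma 7.1 show that this motive is trivial. ∎

**Lemma 7.3.** *Let G be unitary, and put η = ∏ ε_i^{n_i}. Then π ∼ ηπ for every π ∈ Π_φ.*

*Proof.* The character η is the restriction to S_φ of the determinant of Ĝ. The determinant corresponds to a central cocharacter of G. So T_det is pullback along an automorphism of Bun_G × Spd C, namely twisting by a bundle for the centre of G.

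This operator carries π to an ordinary irreducible representation, with coefficient motive Λ. Hence L(π,ηπ)_C ≃ Λ, and we conclude by applying Ψ. ∎

We now go through the cases of the theorem.

*Case 3.* Here r = 1 and n₁ is odd, so η = ε₁. Lemma 7.3 applies directly.

*Case 1.* If r = 1, we are in case 3. If r = 2, take (n₁,n₂) = (2,1), so that η = ε₂. If r = 3, then η = ε₁ε₂ε₃. In both situations every character of S_φ lies in

$$\{1,\varepsilon_1,\dots,\varepsilon_r\}\cdot\{1,\eta\}.$$

By Lemmas 7.2 and 7.3, every member of Π_φ is equivalent to π₀.

*Case 2.* If r = 1, the packet is {π₀, ε₁π₀}. If r = 2, it consists of π₀, the two members ε₁π₀ and ε₂π₀ on the non-split form, and the non-generic member ε₁ε₂π₀. Lemma 7.2 covers every member except this last one.

This proves Theorem 1. The corollary follows from (1), since over C the motive M_V(π,π′) is now a finite direct sum of copies of Λ. ∎

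## 8. Speculations

By Theorem 2, the general conjecture for these groups amounts to the triviality of finitely many motives of order at most two for each packet. By Lemma 7.1, it would be enough to show that they are of abelian type.

Our argument stops for a precise reason. In higher rank, integrating along the highest root leaves a sheaf on a Banach–Colmez space of dimension at least two over k, where motives can vary. The non-generic member for SO(5) is detected only by characters that are nontrivial on Z(F). For such a character, the first integral is no longer defined over k. Both cases need a new idea.

---

## References

[AL] J. Anschütz, A.-C. Le Bras, *A Fourier transform for Banach–Colmez spaces*, arXiv:2111.11116.

[BHN] A. Bertoloni Meli, L. Hamann, K. H. Nguyen, *Compatibility of the Fargues–Scholze correspondence for unitary groups*, Math. Ann. (2024).

[D] A. Ducros, *La structure des courbes analytiques*, book manuscript.

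[DHKZ] P. Daniels, P. van Hoften, D. Kim, M. Zhang, *Igusa stacks and the cohomology of Shimura varieties II*, arXiv:2603.24921.

[F] L. Fargues, *Correspondances de Langlands locales dans la cohomologie des espaces de Rapoport–Zink*, thesis, 2001.

[FS] L. Fargues, P. Scholze, *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.

[GRS] S. Gelbart, J. Rogawski, D. Soudry, *Endoscopy, theta-liftings, and period integrals for the unitary group in three variables*, Ann. of Math. 145 (1997).

[GT] W. T. Gan, S. Takeda, *The local Langlands conjecture for GSp(4)*, Ann. of Math. 173 (2011).

[Ha] L. Hamann, *Compatibility of the Fargues–Scholze and Gan–Takeda local Langlands*, preprint, 2021.

[HKW] D. Hansen, T. Kaletha, J. Weinstein, *On the Kottwitz conjecture for local shtuka spaces*, Forum Math. Pi 10 (2022).

[K] B. Kahn, *Équivalences rationnelle et numérique sur certaines variétés de type abélien sur un corps fini*, Ann. Sci. École Norm. Sup. 36 (2003).

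[Mi] J. S. Milne, *Lefschetz motives and the Tate conjecture*, Compositio Math. 117 (1999).

[MVW] C. Mœglin, M.-F. Vignéras, J.-L. Waldspurger, *Correspondances de Howe sur un corps p-adique*, Lecture Notes in Math. 1291.

[O] OpenAI, *The rational Hodge conjecture for CM abelian varieties*, preprint, September 2026.

[S1] P. Scholze, *Berkovich motives*, arXiv:2412.03382.

[S2] P. Scholze, *Geometrization of the local Langlands correspondence, motivically*, arXiv:2501.07944.
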